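\documentclass[11pt,leqno]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{algorithm,algpseudocode}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\co}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\FS}{\mathrm{FS}}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\size}{size}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\res}{res}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
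\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\numberwithin{algorithm}{section}

\begin{document}

\begin{center}
{\LARGE\bf On separating periods and reconstructing divisors}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove a Liouville inequality for the periods of the second cohomology of any smooth projective variety over the algebraic numbers. If an integral class is not the class of a divisor, then one of its holomorphic periods has absolute value at least $\exp(-B^\kappa)$. Here $B$ bounds the intersection numbers of the class, the height of the variety and the degree of its field of definition, while $\kappa$ depends only on the family in which the variety is taken. The previous bound was doubly exponential and applied to quartic surfaces.

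The same method reconstructs every divisor class on a surface from its periods, up to torsion. In a fixed family the running time is polynomial in the size of the input and in the intersection numbers of the class.
\end{abstract}

\section{Introduction}

By the Lefschetz $(1,1)$-theorem, an integral class $\gamma\in \HH^2(X,\Z)$ on a smooth projective variety comes from a divisor exactly when its holomorphic periods vanish. There are two obstacles to computing with this theorem. Periods are only known approximately, so one must know how many vanishing digits amount to a proof. And once the class is known to be algebraic, one still has to find the equations of a divisor. In this article we show that polynomially many digits suffice on every variety over $\Qbar$ (Theorem~\ref{thm:sep}), and that on every surface the equations can be found in polynomial time (Theorem~\ref{thm:rec}).

The first problem is an instance of the question of Kontsevich and Zagier on testing the equality of periods~\cite{KZ}. For periods of curves that question is settled in~\cite{SOW}. For surfaces, the closest result is due to Lairez and Sert\"oz~\cite{LS23}. They show that a non-zero combination $\sum n_i\alpha_i$, $n_i\in\Z$, of the periods of a quartic surface over $\Qbar$ satisfies
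\begin{equation}\label{eq:LS}
\Big|\sum n_i\alpha_i\Big|>2^{-c^{\max|n_i|^9}},
\end{equation}
with a computable constant $c$ depending on the quartic. The second problem is the subject of the work of Movasati and Sert\"oz~\cite{MS}, which is our starting point. They recover the equations of certain subvarieties of hypersurfaces from an ideal attached to the periods, and ask which subvarieties can be reconstructed in general. Their ideal is studied further in~\cite{CPS}, where it is shown that it need not be generated by the equations of curves.

\subsection{Outline of the method}

The proof of~\eqref{eq:LS} moves the quartic slightly so that $\gamma$ becomes algebraic, and then bounds the height of a Noether--Lefschetz locus through a Hilbert scheme. The first step requires a submersive period map. The second is costly because the number of unknowns grows with $\gamma$. We keep $X$ fixed and use a number of unknowns that is independent of $\gamma$.

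Following Poincar\'e and Lefschetz, we fiber a surface by curves over $\Pp^1$. \emph{Every} class $\gamma$ of degree zero on the fibers gives a holomorphic section $\nu$ of the Jacobian fibration over $\C$, and the holomorphic periods of $\gamma$ obstruct its extension to $\infty$. If these periods are small, then $\nu$ has area $O(1+|\gamma^2|)$ on a very large disc. It is therefore very close to a rational map of degree $O(1+|\gamma^2|)$, see Section~\ref{sec:normal}.

On the other hand, $\nu$ solves an inhomogeneous Picard--Fuchs equation whose right hand side is a polynomial of bounded degree. By a theorem of Manin~\cite{Man} this is an algebraic differential equation. Thus $\nu$ is determined by a point on a fixed algebraic variety, and the rational solutions of bounded degree are the zeros of one determinant on this variety (Section~\ref{sec:eq}). The determinant cannot be very small without having a zero nearby. Such a zero gives a rational section homotopic to $\nu$, hence a divisor of class $\gamma$ (Section~\ref{sec:sep}).

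The description of cohomology classes by normal functions and inhomogeneous equations is classical, see~\cite{Zuc,Sti}. We measure area with the Betti form of~\cite{Mok}, as in~\cite{CGHX}. Our contribution is the quantitative use of these tools for classes which are only approximately of type $(1,1)$.

\subsection{Applications to surfaces in $\Pp^3$}

Let $X\subset\Pp^3$ be a smooth surface of degree $d$ over $\Qbar$, and fix a basis $\gamma_i$ of $\HH_2(X,\Z)$. Our result implies that for $\gamma=\sum n_i\gamma_i$ the integrals of a basis of holomorphic $2$-forms $\omega_j$ either all vanish or satisfy
\[
\max_j\Big|\int_\gamma\omega_j\Big|\ \ge\ \exp\big(-c\max|n_i|^{\kappa}\big),
\]
where $c$ depends on $X$ and the bases, and $\kappa$ only on $d$. For $d=4$ this removes one exponential from~\eqref{eq:LS}. For $d\ge5$ we know of no earlier bound with an explicit rate. The dependence on $X$ is controlled as well: the number of digits needed to prove a relation guessed by the numerical method of~\cite{LS19} is polynomial in the height of $X$ and the degree of its field of definition (Corollary~\ref{cor:P3}).

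\subsection{Reconstructing curves}

Curves in a given class can be found in principle by searching Hilbert or Chow schemes, see~\cite{Sim,PTvL}. The general bounds for such a search are at least exponential in the degree. Algorithm~\ref{alg:curves} lists representatives of all divisor classes with intersection numbers at most $H$, in time polynomial in $H$ and in the bit size of the surface. No hypothesis on the curves is needed.

We do not bound the intersection numbers of a set of generators of the N\'eron--Severi group, so we do not obtain an unconditional algorithm for the Picard number. The exponents produced by our proofs are large and we have not computed them.

\subsection{Fields of definition of Noether--Lefschetz points}

Polynomial bounds for the geometric degrees of Noether--Lefschetz loci are proved in~\cite{Urb}. Our equations give an arithmetic counterpart for isolated points: their heights and the degrees of their fields of definition are polynomial in the intersection numbers of the class (Theorem~\ref{thm:NL}).

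\subsection{Notation}

We view $\Qbar$ inside $\C$. Throughout, $S$ is a closed subvariety of an affine space over $\Q$ and $\pi\colon X\to S$ is a smooth projective morphism with geometrically connected fibers of dimension $n\ge2$. A single variety over a number field $K$ is the case $S=\operatorname{Spec}K$. We fix a projective embedding of $X/S$, with hyperplane class $h$, and generators $\omega_j$ of the $\co(S)$-module $R^{n-2}\pi_*\Omega^n_{X/S}$. For $s\in S(\C)$ and $\gamma\in \HH^2(X_s,\Z)$ put
\[
\Delta(\gamma)=|\gamma\cdot h^{n-1}|+|\gamma^2\cdot h^{n-2}|,\qquad
\eps(\gamma)=\max_j\Big|\int_{X_s}\gamma\wedge\omega_j\Big|.
\]
For surfaces these integrals are the periods of holomorphic $2$-forms on the Poincar\'e dual of $\gamma$. In every dimension, $\gamma$ is algebraic if and only if $\eps(\gamma)=0$. For $s\in S(\Qbar)$ let
\[
\size(s)=[\Q(s):\Q]+\hgt(s),
\]
where $\hgt$ is the absolute logarithmic Weil height on affine space. The letter $C$ denotes positive constants which depend only on the family and on choices made for the family, never on $s$ or $\gamma$. It may change from line to line, while $C_0,C_1,\dots$ are fixed. We normalize $dd^c$ so that $dd^c\log|t|$ is the Dirac mass at $0$.

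\section{Normal functions of arbitrary classes}\label{sec:normal}

In this section we attach a section of a Jacobian fibration to an integral class, and prove that it is close to a polynomial map when the periods of the class are small. The parameter $s$ may be any complex point.

\subsection{Reduction to a pencil}\label{sec:pencil}

Theorems~\ref{thm:sep}, \ref{thm:rec} and~\ref{thm:NL} may be proved after replacing $S$ by a finite \'etale cover of a non-empty principal open subset. Indeed, the complement is handled by noetherian induction. The sizes of corresponding points agree up to a bounded factor, and one passes between these points in polynomial time. A change of the generators $\omega_j$ changes $\eps$ by a factor at most $\exp(C\size(s)^2)$. We make such replacements without comment. Thus $S$ is smooth and integral, and constructions over finite extensions of $\Q(S)$ extend over $S$.

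If $n>2$ we restrict to a family $X'$ of smooth linear sections of dimension two. This preserves $\Delta$. The map $R^2\pi_*\co_X\to R^2\pi_*\co_{X'}$ is algebraic, and injective on each fiber by the Lefschetz hyperplane theorem. So $\gamma$ is algebraic if and only if its restriction is, and the periods of the restriction are fixed $\co(S)$-linear combinations of those of $\gamma$, up to a constant factor. We may therefore assume $n=2$.

Replace $h$ by a multiple so that the genus $g$ of a hyperplane section exceeds $1$ and $\dim\HH^1(X_s,\co)$. Choose a Lefschetz pencil and blow up its base points to get
\[
f\colon Y\to\Pp^1_S.
\]
We let $t$ be the coordinate on $\Pp^1$ and assume that $\infty$ is a regular value. The vanishing cycles are conjugate up to sign and span a non-zero space~\cite[Ch.~3]{Voi}. Hence none is homologous to zero and all fibers are irreducible. Let $F$ be the class of a fiber and $e$ an exceptional curve, which is a section of $f$. To a class $\gamma$ on $X_s$ we associate the class
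\begin{equation}\label{eq:prime}
\gamma'=\gamma-(\gamma\cdot h)\,e\in\HH^2(Y_s,\Z).
\end{equation}
It has the same holomorphic periods, and $\gamma'\cdot F=0$, $|\gamma'^2|\le\Delta(\gamma)+\Delta(\gamma)^2$. Until the end of Section~\ref{sec:eq}, $\gamma$ denotes a class on $Y_s$ with $\gamma\cdot F=0$.

The bundle $\cV=R^1f_*\co_Y$ splits as $\bigoplus_{i=1}^g\co(-a_i)$. Let $\xi_1,\dots,\xi_g$ be the corresponding basis over $\A^1_S$, so that the $t^{-a_i}\xi_i$ form a basis at $\infty$. We identify sections of $\cV$ with their coordinate vectors. The bundle $\cV$ is the Lie algebra of the smooth separated group scheme $\cJ=\Pic^0_{Y/\Pp^1}$, see~\cite[Ch.~9]{BLR}. For fixed $s$ the exponential map $\Exp\colon\cV_s\to\cJ_s$ kills the subsheaf $\Lambda=R^1f_*(2\pi i\Z)$, which is the period lattice over the regular values.

Over the regular values, $\cV$ is a quotient of the first relative de Rham cohomology $\cH$ of $f$. Let $\nabla$ be the Gauss--Manin derivative along $\partial_t$, and view the coordinate functions $\xi_i^*$ of $\cV$ as sections of $\cH^\vee$. The tuples $(\nabla^k\xi_i^*)_i$, $k\ge0$, are linearly dependent over $\Q(S)(t)$. We fix an operator
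\begin{equation}\label{eq:L}
L=\sum_{k=0}^m b_k\partial_t^k,\qquad b_k\in\co(S)[t],\quad b_m\ne0,\qquad \sum_k b_k\nabla^k\xi_i^*=0\ \text{ for all } i.
\end{equation}
Then $m\ge1$, and $L$ annihilates the coordinates of all local sections of $\Lambda$.

Let $P\in\co(S)[t]$ be monic, with invertible discriminant, and have as roots the critical values of $f$ and the zeros of $b_m$. Put
\[
U=\{P\ne0\}\subset\A^1_S,\qquad J=\cJ|_U.
\]
We embed the abelian scheme $J$ in $\Pp^N_U$ by a symmetric line bundle, rigidified along the zero section, whose class is four times the principal polarization.

To measure growth we use
\[
\rho(s)=2+|s|,\qquad\rho(s,t)=\rho(s)+|t|+|P(s,t)|^{-1}.
\]
A locally bounded semialgebraic function on a closed semialgebraic subset of a Euclidean space grows at most polynomially~\cite[\S2.6]{BCR}. Consequently,
\begin{equation}\label{eq:growth}
\text{a locally bounded semialgebraic function on $U(\C)$ is at most $\rho(s,t)^C$.}
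\end{equation}
Distinct roots of $P(s,\cdot)$ are at distance at least $\rho(s)^{-C}$. We fix a power $R_1$ of $\rho(s)$, with exponent independent of $s$, such that $R_1\ge\rho(s)$ and
\begin{equation}\label{eq:R1}
|P(s,t)|\ge1\quad\text{and}\quad\rho(s,t)\le|t|^2\qquad\text{for }|t|\ge R_1.
\end{equation}

\subsection{A section attached to a cohomology class}\label{sec:nu}

A continuous section $\sigma$ of $J_s$ over $W\subset U_s$ has a class $\cl(\sigma)\in\HH^1(W,\Lambda)$, given by the differences of its local logarithms. This class is invariant under homotopy of sections. The Leray spectral sequence assigns to $2\pi i\gamma$ a class $[\gamma]\in\HH^1(\Pp^1,\Lambda)$. With the appropriate sign convention, the following facts are standard, see~\cite{Zuc} and~\cite[Ch.~3, 4, 8]{Voi}.
\begin{enumerate}
\item[(a)] The class $[\gamma]$ determines $\gamma$ modulo $\Z F$, because the fibers are irreducible. The restriction $\HH^1(\Pp^1,\Lambda)\to\HH^1(U_s,\Lambda)$ is injective, because $\Lambda$ is the direct image of its restriction to $U_s$.
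\item[(b)] The image of $[\gamma]$ in $\HH^1(\Pp^1,\cV_s)=\HH^2(Y_s,\co)$ is $\pm2\pi i\,\gamma^{0,2}$.
\item[(c)] Every rational section $\sigma$ of $J_s$ is defined by a divisor $\Gamma$ on $Y_s$ with $\Gamma\cdot F=0$, and $\cl(\sigma)=[\Gamma]|_{U_s}$.
\end{enumerate}
In particular, \emph{if a rational section has class $[\gamma]|_{U_s}$ then $\gamma$ is algebraic}.

Represent $[\gamma]$ by a \v{C}ech cocycle $(\lambda_{kl})$ for a cover of $\Pp^1$ by discs, where each critical value has a neighborhood meeting only one disc. The collections $v=(v_k)$ of local sections of $\cV_s$ with $v_k-v_l=\lambda_{kl}$ form a torsor under $\cV_s$. We call the $v_k$ the branches of $v$. This torsor has holomorphic sections $v$ over $\C$ and $v^\infty$ over $\Pp^1\setminus\{0\}$. Their difference represents the class in~(b). Using the monomial basis of $\HH^1(\Pp^1,\cV_s)$ we choose them so that
\begin{equation}\label{eq:p}
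v-v^\infty=p:=\sum_{i=1}^g\ \sum_{0<j<a_i}p_{ij}\,t^{-j}\xi_i,\qquad|p_{ij}|\le\rho(s)^C\eps(\gamma).
\end{equation}
The bound holds since, by Serre duality, the $p_{ij}$ are fixed $\co(S)$-linear combinations of the periods of $\gamma$, up to a constant factor.

\begin{definition}
We call $\nu=\Exp(v)\colon\C\to\cJ_s$ a \emph{normal function of $\gamma$}. It satisfies $\cl(\nu)=[\gamma]|_{U_s}$.
\end{definition}

Rational functions on $\cJ_s$ are meromorphic along $\nu$. Hence $\nu\colon U_s\to\Pp^N$ extends to a holomorphic map $\C\to\Pp^N$, which we also denote by $\nu$.

\begin{lemma}\label{lem:r}
There is an integer $\ell$, independent of $s$ and $\gamma$, such that $Lv$ is a vector of polynomials in $t$ of degree at most $\ell$.
\end{lemma}
\begin{proof}
The branches of $v$ are holomorphic, also at the critical values, and they differ by solutions of $L$. So $Lv$ is entire. Near $\infty$ we have $v=v^\infty+p$, whose coordinates have poles of order at most $\max|a_i|$. Take $\ell=\max|a_i|+\max\deg_t b_k$.
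\end{proof}

\subsection{The area of a normal function}

Over the regular values, $\cV_s$ is identified as a real vector bundle with $\Lambda\otimes\R$. This trivializes $\cJ_s$ locally as a bundle of real tori. The \emph{Betti form} $\omega$ is the pullback, under these trivializations, of the translation invariant form on a fiber in the class of $\co(1)$, see~\cite{Mok} and~\cite[\S2]{CGHX}. Let $\|u\|^2=\omega(u,iu)$ be the induced norm on the fibers of $\cV_s$. Up to a constant factor it is dual to the $L^2$-norm on holomorphic $1$-forms.

Let $\sigma$ be a smooth section with local logarithm $u$. In the above trivialization its derivative is $u_1\,dt+u_2\,d\bar t$ with $u_1,u_2\in\cV_s$. Since sections of $\Lambda$ are holomorphic, $u_2=\partial u/\partial\bar t$. Evaluating $\omega$ on $u_1+u_2$ and $i(u_1-u_2)$ gives
\begin{equation}\label{eq:betti}
\sigma^*\omega=\big(\|u_1\|^2-\|\partial u/\partial\bar t\|^2\big)\,dA,
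\end{equation}
where $dA$ is the Lebesgue measure.

\begin{lemma}\label{lem:metric}
The following hold for all $s\in S(\C)$.
\begin{enumerate}
\item On $J_s$ we have $\omega=\omega_\FS+dd^c\lambda$, where $\omega_\FS$ is the Fubini--Study form and $|\lambda|\le C_0\log\rho(s,t)$.
\item On $U_s$ we have $\|\xi_i\|\le\rho(s,t)^C$.
\item Two continuous sections of $J_s$ over $W\subset U_s$ are homotopic if their distance in $\Pp^N$ is less than $\rho(s,t)^{-C}$ at each $t\in W$.
\end{enumerate}
\end{lemma}
\begin{proof}
The isomorphism $[2]^*\co(1)\simeq\co(4)$ gives $\frac14[2]^*\omega_\FS=\omega_\FS+dd^c\varphi$, where $e^\varphi$ is a positive continuous semialgebraic function on $J(\C)$. As $J\to U$ is proper, \eqref{eq:growth} shows $|\varphi|\le C\log\rho(s,t)$. Put $\lambda=\sum_{k\ge0}4^{-k}\varphi\circ[2^k]$. Then $\omega_\FS+dd^c\lambda$ is the weak limit of $4^{-k}[2^k]^*\omega_\FS$. In a real trivialization this limit kills the terms involving $dt$ or $d\bar t$ and averages the others over the torus. So it equals $\omega$.

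On a fiber, $\omega$ is the average of the translates of $\omega_\FS$. Thus $\|\xi_i\|$ is at most the largest Fubini--Study length of the invariant vector field $\xi_i$ on that fiber, and~\eqref{eq:growth} applies.

For the last item, embed $\Pp^N(\C)$ in the Euclidean space of Hermitian matrices. The reach of $J_{s,t}$ is the supremum of the numbers $a\le 1$ such that each point within distance $a$ of $J_{s,t}$ has a unique nearest point on it. It is a semialgebraic function of $(s,t)$, and it is locally bounded away from zero since $J\to U$ is smooth and proper. By~\eqref{eq:growth} it is at least $\rho(s,t)^{-C}$. Join the two sections by line segments and project to the nearest point of the fiber.
\end{proof}

\begin{proposition}\label{prop:area}
There is a constant $C_1$ such that, if $R\ge R_1$ and $\eps(\gamma)R^{C_1}\le1$, then
\[
\int_{U_s\cap\{|t|<R\}}\nu^*\omega\le C(1+|\gamma^2|).
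\]
\end{proposition}
\begin{proof}
By \eqref{eq:R1}, \eqref{eq:p} and Lemma~\ref{lem:metric} we may choose $C_1$ so that $\|p\|\le\eps(\gamma)R^{C_1}\le 1$ on $R\le|t|\le2R$. Let $\chi$ be a smooth function equal to $0$ for $|t|\le R$ and to $1$ for $|t|\ge2R$, with $\int|d\chi|^2dA\le C$. Then $v-\chi p$ extends smoothly over $\Pp^1$, as it equals $v^\infty$ near $\infty$.

Near each critical value $t_i$ we further multiply the branch of $v$ by a smooth function $\chi_k$, equal to $0$ for $|t-t_i|\le k^{-2}$ and to $1$ for $|t-t_i|\ge k^{-1}$. A logarithmic cutoff has $\int|d\chi_k|^2dA\to0$ as $k\to\infty$. Call the result $\tilde v$ and let $\tilde\nu=\Exp(\tilde v)$.

View the branches of $\tilde v$ as smooth sections of the flat bundle $\Lambda\otimes\R$. Their differentials glue to a closed $1$-form $\alpha$, compactly supported in the set of regular values, which represents $\pm[\gamma]$. The form $\tilde\nu^*\omega$ is a fixed multiple of $Q(\alpha\wedge\alpha)$, where $Q$ is the intersection form of the fibers. The Leray spectral sequence is compatible with cup products, so
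\[
\Big|\int_{\Pp^1}\tilde\nu^*\omega\Big|\le C|\gamma^2|.
\]
By~\eqref{eq:betti}, the negative part of $\tilde\nu^*\omega$ has mass at most
\[
\int\|p\|^2|d\chi|^2dA+\sum_{t_i}\int\|v\|^2|d\chi_k|^2dA.
\]
The first term is at most $C$. For fixed $s$ and $\gamma$, the norm $\|v\|$ is bounded near $t_i$. Indeed, $v$ is holomorphic at $t_i$, and by Fatou's lemma the $L^2$-norm on the dual bundle $\cV_s^\vee=f_*\omega_{Y_s/\Pp^1}$ is bounded below near $t_i$ by a continuous norm. So the second term tends to zero. Finally, $\tilde\nu=\nu$ on $|t|<R$ outside the discs $|t-t_i|<k^{-1}$, and $\nu^*\omega\ge0$. Let $k\to\infty$.
\end{proof}

\subsection{Approximation by polynomials}

\begin{proposition}\label{prop:approx}
There is a constant $C_2$ with the following property. Let $D\ge C_2(1+|\gamma^2|)$ be an integer. Suppose that $R>R_1$ and $\eps(\gamma)R^{C_1}\le1$, where $R=\infty$ is allowed if $\eps(\gamma)=0$. Then on $|t|<R$ the map $\nu$ has a holomorphic lift $x(t)=\sum c_kt^k\in\C^{N+1}\setminus\{0\}$ such that
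\[
\max_{|t|=1}|x(t)|\ge\rho(s)^{-C},\qquad|c_k|\le R_1^D\ \text{ for all }k,\qquad|c_k|\le R^{D-k}\ \text{ for }k>D.
\]
In particular, if $\gamma$ is algebraic then $\nu$ is given by polynomials of degree at most $D$.
\end{proposition}
\begin{proof}
Start with any lift $x$ and consider
\[
\psi=\log|x|+\lambda\circ\nu+C_0\log|P|.
\]
On $U_s$ we have $dd^c\psi=\nu^*\omega\ge0$ and
\begin{equation}\label{eq:psi}
\big|\psi-\log|x|\big|\le C\log\rho(s,t).
\end{equation}
Near a root $t_i$ of $P$, Lemma~\ref{lem:metric} gives $2C_0\log|t-t_i|-O(1)\le\psi\le O(1)$. Hence $\psi$ extends to a subharmonic function with a mass of at most $2C_0$ at $t_i$. By Proposition~\ref{prop:area}, the measure $\eta=dd^c\psi$ on $|t|<R$ has total mass $|\eta|\le C(1+|\gamma^2|)$.

A harmonic function on a disc or on $\C$ is the logarithm of the modulus of a holomorphic unit. After multiplying $x$ by such a unit we therefore have
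\[
\psi(t)=\int\log\frac{|t-w|}{\max(1,|w|)}\,d\eta(w)\ \le\ |\eta|\log(1+|t|).
\]
Together with \eqref{eq:R1} and~\eqref{eq:psi}, this gives $|x(t)|\le|t|^{2|\eta|+C}\le|t|^D$ for $R_1\le|t|<R$, provided $C_2$ is large. Cauchy's inequalities on the circle of radius $R_1$ and on circles of radius tending to $R$ give the bounds for $c_k$.

The mean of $\psi$ on the unit circle is zero. The mean of $\log|P|$ is non-negative as $P$ is monic, and $\log|P|\le C\log\rho(s)$ on this circle. So the mean of $\log\rho(s,t)$ is at most $C\log\rho(s)$. By~\eqref{eq:psi} the mean of $\log|x|$ is at least $-C\log\rho(s)$.
\end{proof}

\section{Equations for rational sections}\label{sec:eq}

We now place all normal functions in one finite dimensional algebraic family of germs, and write down the equation of the rational ones. Fix $a\in\{0,\dots,N\}$. Let $V\subset J$ be the affine chart $x_a\ne0$, with coordinates $y=(y_j)=(x_j/x_a)$. It is closed in $U\times\A^N$.

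\subsection{An algebraic differential equation}

The first half of the next lemma is Manin's~\cite{Man}. We include a proof since we need it with parameters and over $\Q$.

\begin{lemma}\label{lem:manin}
There are vectors of polynomials $\mu$ and $G$ with rational coefficients such that, for all $s\in S(\C)$, every local holomorphic section $y(t)$ of $V_s\to U_s$ with logarithm $u(t)$ satisfies
\begin{align}
Lu&=\mu\big(s,t,P^{-1},y,y',\dots,y^{(m)}\big),\label{eq:mu}\\
y^{(m)}&=G\big(s,t,P^{-1},y,y',\dots,y^{(m-1)},Lu\big).\label{eq:G}
\end{align}
\end{lemma}
\begin{proof}
Let $V^{(k)}$ be the variety of $k$-jets, in the variable $t$, of sections of $V\to U$. It is smooth and affine over $\Q$, with coordinates $s,t,P^{-1},y,\dots,y^{(k)}$.

The universal vector extension $J^\natural\to J$ is a smooth commutative group scheme over $U$ with Lie algebra $\cH$. It carries an algebraic vector field, defined over $\Q$ and lifting $\partial_t$, whose integral curves are the exponentials of flat sections of $\cH$, see~\cite{MM} and~\cite{Bos}. As $V$ is affine, $J^\natural\to J$ has a section over $V$. Use it to lift $y(t)$, and let $w(t)\in\cH$ be the logarithm of the lift which maps to $u(t)$. The velocity of the lift minus the vector field is a vertical vector, and translation identifies it with $\nabla w$. So $\nabla w$ is given by a morphism $V^{(1)}\to\cH$, and $\nabla^kw$ by a morphism $V^{(k)}\to\cH$ for each $k\ge1$. Expand $L\langle\xi_i^*,w\rangle$ by the Leibniz rule. The terms in which $w$ is not differentiated cancel by~\eqref{eq:L}. This proves~\eqref{eq:mu}.

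Truncation and $\mu$ define a morphism $V^{(m)}\to V^{(m-1)}\times\A^g$. It is bijective on complex points, because $\Exp$ is a local isomorphism and $b_m$ does not vanish on $U$. A bijective morphism of smooth varieties in characteristic zero is an isomorphism. Its inverse gives~\eqref{eq:G}.
\end{proof}

\begin{definition}
Let $Z=Z_a=V^{(m-1)}\times\A^{g(\ell+1)}$, where the second factor parametrizes vectors $r(t)$ of $g$ polynomials of degree at most $\ell$. For $z\in Z(\C)$ lying over $(s,t_0)\in U$, let $y_z$ be the unique germ at $t_0$ of a section of $V_s$ which has the prescribed $(m-1)$-jet and whose logarithm solves $Lu=r$.
\end{definition}

By Lemma~\ref{lem:r}, the germ of a normal function at any point where it lies in $V$ is of the form $y_z$. The variety $Z$ does not depend on $\gamma$.

Consider the following derivation of the polynomial ring in the coordinates of $Z$, where $w$ now stands for the coordinate $P^{-1}$:
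\[
\cD=\partial_t-w^2\frac{\partial P}{\partial t}\,\partial_w+\sum_{k<m-1}y^{(k+1)}\cdot\partial_{y^{(k)}}+G\big(s,t,w,y,\dots,y^{(m-1)},r(t)\big)\cdot\partial_{y^{(m-1)}}.
\]
Equation~\eqref{eq:G} shows that
\begin{equation}\label{eq:taylor}
y_z(t_0+\tau)=\sum_{k\ge0}\frac{(\cD^ky)(z)}{k!}\,\tau^k.
\end{equation}
Let $c$ be a common denominator for $\cD$. By induction on $k\ge1$, the entries of $c^k\cD^ky$ are integer polynomials of degree at most $Ck$, and the absolute values of their coefficients have sum at most $(Ck)^k$.

\subsection{A determinant}

Let $D\ge1$ and $M=C_3D$, where the integer $C_3\ge2$ is chosen in the next lemma. Let $A(z)$ be the matrix of the linear map which sends a polynomial $b(\tau)$ of degree at most $D$ to the coefficients of $\tau^{D+1},\dots,\tau^M$ in all entries of $b(\tau)\,y_z(t_0+\tau)$. Put
\[
\Phi_D(z)=\det\big(\overline{A(z)}^{\,t}A(z)\big)\ge0.
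\]
This is a polynomial with rational coefficients in the real and imaginary parts of the coordinates of $z$. By~\eqref{eq:taylor} its degree is at most $CD^2$, and its coefficients and their common denominator are at most $\exp(CD^3)$. As the number of variables is fixed, it can be computed in time polynomial in $D$.

We say that a rational section has \emph{degree at most $D$} if its homogeneous coordinates are polynomials of degree at most $D$.

\begin{lemma}\label{lem:pade}
If $C_3$ is large enough then, for $z\in Z(\C)$, we have $\Phi_D(z)=0$ if and only if $y_z$ is the germ of a rational section $\sigma_z$ of degree at most $D$. In this case $b\,y_z$ is a vector of polynomials of degree at most $D$ for every $b\in\ker A(z)$.
\end{lemma}
\begin{proof}
The denominator of such a section lies in $\ker A(z)$. Conversely, let $0\ne b\in\ker A(z)$, let $q$ be the truncation of $b\,y_z$ in degree $D$, and set $\tilde y=q/b$. Then $\tilde y-y_z$ vanishes at $t_0$ to order at least $M+1-D$. Substitute $\tilde y$ into the equations of $V$ and into the equation $y^{(m)}=G(s,t,P^{-1},y,\dots,y^{(m-1)},r)$. The errors are rational functions of $t$ of degree at most $CD$ which vanish at $t_0$ to order at least $M+1-D-m$. For large $C_3$ they are zero. So $\tilde y$ and $y_z$ solve the same differential equation with the same initial conditions, and they coincide.
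\end{proof}

\begin{lemma}\label{lem:flat}
Along any path in $\{z\in Z(\C):t=t_0,\ \Phi_D(z)=0\}$, the classes $\cl(\sigma_z)\in\HH^1(U_s,\Lambda)$ are obtained from one another by parallel transport.
\end{lemma}
\begin{proof}
A rational section of $J_s$ is regular on $U_s$ by properness. Locally on the path, choose the logarithm $u_z$ of $y_z$ so that its $(m-1)$-jet at $t_0$ is continuous in $z$. The linear equation $Lu_z=r$ has no singularities on $U_s$. So the continuation of $u_z$ along a fixed loop is continuous in $z$, and it is again a logarithm of $\sigma_z$. Its difference with $u_z$ lies in $\Lambda$ and is therefore locally constant. These differences form the monodromy cocycle which defines $\cl(\sigma_z)$.
\end{proof}

\section{Separation of periods}\label{sec:sep}

The arithmetic of $s$ enters only through the following bound, which we state in the form we need.

\begin{theorem}[Jeronimo--Perrucci--Tsigaridas, Theorem~1 of~\cite{JPT}]\label{thm:JPT}
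Let $\mathcal K$ be a compact connected component of a subset of $\R^k$ defined by $l$ polynomial equations and non-strict inequalities, and let $\Phi$ be a further polynomial. Suppose that all these polynomials have degree at most $d\ge2$ and integer coefficients bounded by $e^b$, $b\ge1$. If the minimum of $\Phi$ on $\mathcal K$ is not zero, then its absolute value is at least $\exp(-b\,d^{\,c})$, where $c$ depends only on $k$ and $l$.
\end{theorem}

We also use the Mahler measure $\cM(q)=|c|\prod\max(1,|w_i|)$ of a polynomial $q=c\prod(t-w_i)$ of degree at most $D$. It is multiplicative, and the sum of the absolute values of the coefficients of $q$ lies between $\cM(q)$ and $2^D\cM(q)$. If $|t|\le T$ with $T\ge 1$, and $t$ has distance at least $\delta\le1$ from the roots, then comparing factor by factor gives
\begin{equation}\label{eq:mahler}
|q(t)|\ge\cM(q)\,(\delta/2T)^D.
\end{equation}

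\begin{theorem}\label{thm:sep}
Let $X\to S$ be a smooth projective family over $\Q$ as in the Notation. There is a constant $\kappa$ such that, for every $s\in S(\Qbar)$ and every $\gamma\in\HH^2(X_s,\Z)$, either $\gamma$ is algebraic or
\[
\eps(\gamma)\ \ge\ \exp\Big(-\big(1+\size(s)+\Delta(\gamma)\big)^\kappa\Big).
\]
\end{theorem}
\begin{proof}
We make the reductions of Section~\ref{sec:pencil}. Put $B=1+\size(s)+\Delta(\gamma)$ and then replace $\gamma$ by the class~\eqref{eq:prime}. Assume $\gamma$ is not algebraic and let $R=\eps(\gamma)^{-1/C_1}$.

We write $E$ for any quantity of the form $\exp(B^C)$, which may grow from line to line. We must show $R\le E$, so we may assume that $R$ is larger than each of the finitely many quantities $E$ appearing in Steps 1--3. Choose $D\le CB^2$ as in Proposition~\ref{prop:approx}. Note that $\rho(s)$, $R_1$ and $E^D$ are all bounded by some $E$.

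Let $x$ be the lift of the normal function $\nu$ given by Proposition~\ref{prop:approx}, and let $q=\sum_{k\le D}c_kt^k$. With $T=2R_1+D+\deg P+1$ we have
\begin{equation}\label{eq:xq}
|x|\le E,\qquad|q|\le E,\qquad|x-q|\le\sum_{k>D}R^{D-k}T^k\le E/R\qquad\text{on }|t|\le T.
\end{equation}

\emph{Step 1: a point of $Z$.} By the lower bound in Proposition~\ref{prop:approx}, some coordinate $q_a$ has $\cM(q_a)\ge1/E$. Since $P$ is monic, $\cM(Pq_a)\ge1/E$. By Lagrange interpolation there is an integer $0\le t_0\le D+\deg P$ with $|P(t_0)q_a(t_0)|\ge1/E$. Both factors are at most $E$, so both are at least $1/E$. By~\eqref{eq:xq} there is a disc of radius $1/E$ around $t_0$ on which $|P|\ge1/E$ and $|x_a|\ge1/E$.

On this disc $\nu$ lies in the chart $x_a\ne0$ and $y=(x_j/x_a)$ is bounded by $E$. Cauchy's inequalities bound the Taylor coefficients of $y$ at $t_0$, up to order $\max(M,m)$, by $E$. Applied to~\eqref{eq:mu}, they also bound the coefficients of the polynomial $r=Lv$. Hence $y=y_z$ for a point $z\in Z_a(\C)$ over $(s,t_0)$ with $|z|\le E$.

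\emph{Step 2: the determinant is small at $z$.} On the same disc
\begin{equation}\label{eq:err}
q_ay_j-q_j=(q_a-x_a)y_j+(x_j-q_j)
\end{equation}
is bounded by $E/R$, and so are its Taylor coefficients up to order $M$. Therefore $|A(z)q_a|\le E/R$. The coefficient vector of $q_a(t_0+\tau)$ has norm at least $|q_a(t_0)|\ge1/E$. So one singular value of $A(z)$ is at most $E/R$, and the other $D$ are at most $E$. We obtain
\begin{equation}\label{eq:small}
\Phi_D(z)\le E/R.
\end{equation}

\emph{Step 3: the determinant has no zero near $z$.} We claim that there is $\theta\in[1/E,1]$ such that $\Phi_D(\tilde z)\ne0$ for all $\tilde z\in Z(\C)$ over $(s,t_0)$ with $|\tilde z-z|\le\theta$.

Suppose that $\tilde z$ is such a zero, for some $\theta\le1$. By Lemma~\ref{lem:pade} the germ $\tilde y=y_{\tilde z}$ is a rational section $\sigma$. Write $\tilde y_j=\tilde q_j/\tilde q_a$ with polynomials of degree at most $D$ and $\cM(\tilde q_a)=1$. By~\eqref{eq:taylor}, the Taylor coefficients of $y-\tilde y$ up to order $2D$ are at most $E\theta$. In the identity
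\[
\tilde q_aq_j-q_a\tilde q_j=\tilde q_a(q_j-q_ay_j)+q_a\tilde q_a(y_j-\tilde y_j)
\]
the left hand side is a polynomial of degree at most $2D$. By the bound on~\eqref{eq:err}, all of its coefficients in $\tau$ are at most $E(\theta+1/R)$. Thus
\begin{equation}\label{eq:cross}
|\tilde q_aq_j-q_a\tilde q_j|\le E(\theta+1/R)\qquad\text{on }|t|\le T.
\end{equation}

Draw closed discs of radius $\delta$ around the roots of $Pq_a\tilde q_a$. Whenever two discs meet, replace them by one disc which contains both and whose radius is at most the sum of their radii. We end with disjoint discs whose diameters add up to at most $2\delta(2D+\deg P)$. Choose $\delta\ge1/E$ so that this sum is less than $1$ and less than the distance between any two roots of $P$. Some circle centered at $0$, of radius between $R_1$ and $2R_1$, misses all these discs. Let $W$ be the part of its interior lying outside the discs. All roots of $P$ are inside the circle and each disc contains at most one. So $\pi_1(W)\to\pi_1(U_s)$ is surjective, and $\HH^1(U_s,\Lambda)\to\HH^1(W,\Lambda)$ is injective.

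By~\eqref{eq:mahler}, the functions $|P|$, $|q_a|$ and $|\tilde q_a|$ are at least $1/E$ on $W$. In particular $\rho(s,t)\le E$ there. Now \eqref{eq:xq} and~\eqref{eq:cross} show that the distance between $\nu(t)$ and $\sigma(t)$ is at most $E(\theta+1/R)$ on $W$. None of the quantities $E$ so far depends on $\theta$. Hence for a suitable $\theta\ge1/E$, and $R$ large, Lemma~\ref{lem:metric} shows that $\nu$ and $\sigma$ are homotopic over $W$. Then $\cl(\sigma)=[\gamma]|_{U_s}$, and $\gamma$ is algebraic by Section~\ref{sec:nu}. This contradiction proves the claim.

\emph{Step 4: conclusion.} We may assume that $1/\theta$ is an integer. Choose a point $z_0$ with coordinates in $\Q(i)$, having numerators and denominators at most $E$, such that $|z-z_0|\le\theta/2$. In the real coordinates of the ambient space of $Z$, impose the equations of $Z$, the equation $t=t_0$, the minimal polynomials over $\Z$ of the coordinates of $s$, and the inequality $|\cdot-z_0|^2\le\theta^2/4$. Let $\mathcal K$ be the connected component of $z$ in this compact set. The minimal polynomials have finitely many roots, so $\mathcal K$ lies over $(s,t_0)$. By Step 3, $\Phi_D$ is positive on $\mathcal K$.

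The numbers of variables and of conditions depend only on the family. After clearing denominators, all the polynomials involved, including $\Phi_D$, have degree at most $B^C$ and coefficients at most $E$. Theorem~\ref{thm:JPT} gives $\Phi_D(z)\ge1/E$. Comparing with~\eqref{eq:small} we find $R\le E$.
\end{proof}

For surfaces in $\Pp^3$ the holomorphic $2$-forms are Griffiths residues. Let $\Omega=\sum_i(-1)^ix_i\,dx_0\cdots\widehat{dx_i}\cdots dx_3$.

\begin{corollary}\label{cor:P3}
For each $d\ge4$ there is a constant $\kappa_d$ with the following property. Let $X\subset\Pp^3$ be a smooth surface defined by a form $\phi$ of degree $d$ with coefficients in a number field $K\subset\C$. If $\gamma\in\HH_2(X,\Z)$ satisfies
\[
\Big|\int_\gamma\res\frac{x^\alpha\,\Omega}{\phi}\Big|<\exp\Big(-\big(1+[K:\Q]+\hgt(\phi)+\Delta(\gamma)\big)^{\kappa_d}\Big)
\]
for all monomials $x^\alpha$ of degree $d-4$, then these integrals vanish and $\gamma$ is the class of a divisor.
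\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:sep} to the universal surface over $S=\{(\phi,w):w\operatorname{disc}(\phi)=1\}$. The height of $(\phi,w)$ is at most $C(1+\hgt(\phi))$.
\end{proof}

\section{Reconstruction}\label{sec:rec}

The zeros of $\Phi_D$ account for all algebraic classes of bounded size, so we can find curves by solving $\Phi_D=0$. We rely on the fact that the following tasks take polynomial time in the degrees and bit sizes of the input when the number of variables is fixed: finding a point with algebraic coordinates in each connected component of a semialgebraic set~\cite[Ch.~13]{BPR}, elimination and decomposition of algebraic sets~\cite{CG}, factoring over number fields~\cite{Len}, and computing Puiseux expansions~\cite{Chi}. A tuple of algebraic numbers is given inside a number field with a specified complex embedding.

\subsection{Curves from their periods}

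Let $X\to S$ be a family of surfaces, and fix generators of its second relative algebraic de Rham cohomology. As in~\cite{MS}, the \emph{periods} of an algebraic class on $X_s$, $s\in S(\Qbar)$, are the integrals of these generators over it, divided by $2\pi i$. They are algebraic numbers, and they determine the class up to torsion.

\begin{theorem}\label{thm:rec}
For each family of surfaces $X\to S$ as in the Notation there is an algorithm which, given $s\in S(\Qbar)$ and an integer $H\ge1$, does the following in time polynomial in $H$ and in the bit size of the input.
\begin{enumerate}
\item It lists effective divisors $\Gamma_1,\dots,\Gamma_k$ on $X_s$, by equations and multiplicities, such that every algebraic class $\gamma$ with $\Delta(\gamma)\le H$ is congruent modulo $\Z h$ to the class of some $\Gamma_i$.
\item Given in addition the periods of such a class $\gamma$, it returns a divisor whose class is $\gamma$ up to torsion.
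\end{enumerate}
In particular, the equations of these divisors have polynomially bounded height and are defined over fields of polynomially bounded degree.
\end{theorem}

\begin{algorithm}
\caption{Curves representing all classes with $\Delta\le H$}\label{alg:curves}
\begin{algorithmic}[1]
\Procedure{Curves}{$s$, $H$}
\State $D\gets\lceil C_2(1+H+H^2)\rceil$
\State $t_0\gets$ an integer in $[0,\deg P]$ with $P(s,t_0)\ne0$
\For{$a=0,\dots,N$}
\State $\Sigma\gets$ a point in each connected component of $\{z\in Z_a(\C)\text{ over }(s,t_0):\Phi_D(z)=0\}$
\For{$z\in\Sigma$}
\State $b\gets$ a non-zero element of $\ker A(z)$
\State $\sigma_z\gets(\text{truncation of }b\,y_z\text{ in degree }D)/b$
\State \textbf{output} the curve swept out by the divisors of degree $g$ attached to $\sigma_z$
\EndFor
\EndFor
\EndProcedure
\end{algorithmic}
\end{algorithm}

\begin{proof}
We make the reductions of Section~\ref{sec:pencil} and run Algorithm~\ref{alg:curves}. Let us first explain its output step. Stratify $J$ into finitely many affine subvarieties such that each stratum carries a family of effective divisors $\Gamma_\xi$ of degree $g$ on the fibers of $f$, with $\Gamma_\xi-g\,e$ representing the point $\xi$. This is possible by Riemann--Roch over the generic point of a stratum and noetherian induction. Refining the strata, we may assume that the Chow form $\prod_{x\in\Gamma_\xi}\langle u,x\rangle$, taken in the projective space containing $X$, is given up to a non-zero scalar by a form in $u$ with regular coefficients. These data depend only on the family.

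Substitute $\sigma_z(t)$ into the Chow form of the stratum containing its generic point. Clearing denominators and removing the content gives a polynomial $\Psi(t,u)$. It describes a horizontal effective divisor $\tilde\Gamma$ on $Y_s$ such that $\tilde\Gamma-g\,e$ defines $\sigma_z$. The irreducible factors of $\Psi$ give the components of $\tilde\Gamma$ and their multiplicities. The component belonging to a factor $\Psi_1$ consists of the pairs $(t,x)$ such that $\Psi_1(t,u)=0$ whenever $\langle u,x\rangle=0$. Eliminating $u$ and $t$ gives equations for its image in $X_s$, and we discard the components contracted to points. This yields the pushforward $\Gamma$ of $\tilde\Gamma$. Apart from linear algebra, all steps involve a fixed number of variables and polynomials of polynomial degree and bit size. So the running time is polynomial.

Now let $\gamma$ be algebraic with $\Delta(\gamma)\le H$, and let $\gamma'$ be as in~\eqref{eq:prime}. By Proposition~\ref{prop:approx}, a normal function of $\gamma'$ is a rational section of degree at most $D$. By Lemmas~\ref{lem:r} and~\ref{lem:pade}, its germ at $t_0$ comes from a zero of $\Phi_D$ on some $Z_a$. The algorithm finds a point $z$ in the same connected component, and connected semialgebraic sets are path connected. Lemma~\ref{lem:flat} gives $\cl(\sigma_z)=[\gamma']|_{U_s}$. By (a) and (c) of Section~\ref{sec:nu}, the class of $\tilde\Gamma-g\,e$ is $\gamma'$ modulo $\Z F$. Pushing forward to $X_s$, the class of $\Gamma$ is $\gamma$ modulo $\Z h$. This proves the first item.

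For the second item we compute the periods of each $\Gamma_i$. Represent each de Rham generator, once and for all, by a \v{C}ech--de Rham cocycle on an affine cover $(X_j)$ of $X$, and let $(\beta_{jk})$ be its component consisting of $1$-forms. Consider an irreducible curve which meets $X_j$. For each point $x$ of its normalization choose an index $k(x)$ with $x$ mapping into $X_{k(x)}$, taking $k(x)=j$ when possible. Up to a fixed sign, the period of the curve is the finite sum $\sum_x\res_x\beta_{j,k(x)}$. This sum is computed in polynomial time from Puiseux expansions on a plane model, by taking traces over conjugate branches. It remains to select an $i$ for which the periods of $\gamma$ and of $\Gamma_i$ differ by an integer multiple of those of $h$, and to add this multiple of a hyperplane section to $\Gamma_i$.
\end{proof}

\subsection{Bounds on isolated Noether--Lefschetz points}

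We return to families of any dimension, and let $s$ be one of the unknowns.

\begin{theorem}\label{thm:NL}
For each family $X\to S$ as in the Notation there is a constant $\kappa$ with the following property. Let $s\in S(\C)$ and let $\gamma\in\HH^2(X_s,\Z)$ be algebraic. Suppose that $s$ is an isolated point of the locus where the parallel transport of $\gamma$ remains algebraic. Then $s\in S(\Qbar)$ and
\[
[\Q(s):\Q]+\hgt(s)\le(2+\Delta(\gamma))^\kappa.
\]
\end{theorem}
\begin{proof}
The reductions of Section~\ref{sec:pencil} preserve the hypothesis. Take $H=\Delta(\gamma)+1$ and choose $D$ and $t_0$ as in Algorithm~\ref{alg:curves}. A normal function of $\gamma'$ gives a point $z$ of the real algebraic set
\[
\{z\in Z_a(\C):t=t_0,\ \Phi_D(z)=0\}
\]
for some $a$. By Lemma~\ref{lem:flat}, the parallel transport of $\gamma$ stays algebraic along any path in this set starting at $z$. Since $s$ is isolated, the connected component of $z$ lies entirely over $s$.

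The set is defined in a fixed number of variables by integer polynomials whose degrees and bit sizes are polynomial in $H$. By~\cite[Ch.~13]{BPR}, each of its components contains an algebraic point of degree and height polynomial in $H$. The coordinates of $s$ are among the complex coordinates of such a point.
\end{proof}

\end{document}
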